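\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\sR}{\mathsf{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Short abnormals and the Weyl remainder]{Short abnormals and the remainder in the sub-Riemannian Weyl law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Weyl law for equiregular sub-Riemannian (sR) Laplacians admits no remainder estimate with a power saving independent of the step. For every $\delta>0$ we construct a smooth equiregular structure on a ball, of Hausdorff dimension $Q$, whose Dirichlet counting function is not $c\lambda^Q+O(\lambda^{Q-\delta})$. The failure takes place in the interior, where the wave trace is not conormal at time zero. Its source is an Aharonov--Bohm effect along short closed abnormal curves.
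\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A sub-Riemannian (sR) structure is a bracket generating subbundle $E$ of the tangent bundle together with a metric on it; see \cite{Mon02} for the basic theory. Such a structure may have \emph{abnormal} curves. These are horizontal curves governed by covectors that annihilate $E$, and they have no Riemannian counterpart. The sR Laplacian is hypoelliptic \cite{Hor67}. One would like to know which Riemannian theorems about the spectrum hold for it, and what the abnormal curves contribute.

The first test is the Weyl law with sharp remainder \cite{Hor68}. It was extended to three dimensional contact manifolds by Melrose \cite{Mel84} and to four dimensional quasi-contact manifolds by Savale \cite{Sav}. The latter have abnormal curves, but these do not spoil the remainder. We show here that in high step, abnormal curves can make the remainder almost as large as the main term.

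Consider a smooth equiregular sR structure on $\R^d$ of Hausdorff dimension $Q$. Let $\Delta\geq0$ be its Laplacian with respect to Lebesgue measure, with Dirichlet conditions on the unit ball $\Omega$. Let $\varphi_j$ be an orthonormal basis of eigenfunctions, with eigenvalues $\lambda_j^2$. For a function $\psi$ put
\[
N(\lambda)=\#\{j:\lambda_j\le\lambda\},\qquad N_\psi(\lambda)=\sum_{\lambda_j\le\lambda}\int\psi\,|\varphi_j|^2 .
\]
M\'etivier \cite{Met} proved that $N(\lambda)\sim c\lambda^Q$. In this normalization the remainder in \cite{Hor68,Mel84,Sav} is $O(\lambda^{Q-1})$. Our main result is the following.

\begin{thm}\label{thm:main}
There is an absolute constant $a_0$ with the following property. For every sufficiently large odd integer $s$ there is a smooth equiregular sR structure of step $s$ on some $\R^d$ such that
\begin{equation}\label{eq:main}
N(\lambda)-c\lambda^Q\neq O\big(\lambda^{Q-a_0/s}\big)\qquad\text{for every constant }c .
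\end{equation}
The same holds for $N_\psi$, for some $\psi\in C_c^\infty(\Omega)$.
\end{thm}

Thus the sharp Weyl law fails by a power of $\lambda$, and no fixed power saving can replace it. The statement about $N_\psi$ shows that the boundary is not responsible. A change of volume form moves each $\lambda_j^2$ by $O(1)$, so \eqref{eq:main} holds for every smooth volume.

Sharp Weyl laws are usually deduced from a small time expansion of the wave trace, such as the expansion in powers and logarithms in \cite{Sav}. Call a distribution \emph{conormal at zero} if, on some interval around $t=0$, its images under all powers of $t\partial_t$ lie in one Sobolev space. A distribution with such an expansion is conormal at zero.

\begin{thm}\label{thm:wave}
For the structure and the cutoff of Theorem \ref{thm:main}, the wave trace $\tr\psi\cos(t\sqrt\Delta)$ is not conormal at zero.
\end{thm}

By contrast, the localized heat trace of an equiregular structure has a complete expansion in powers \cite{CHT}. So the heat equation does not detect the effect. We know of no earlier equiregular example in which the remainder exceeds $\lambda^{Q-1}$ by a power of $\lambda$.

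We describe the mechanism in units where the frequency $\lambda$ equals one. On a nilpotent group, a partial Fourier transform turns the Laplacian into a family of magnetic Schr\"odinger operators. In the group of $m$-jets of holomorphic functions $y_0(z)$, the jets of $y_0=\mathrm{const}/z$ along circles give closed horizontal curves. A suitable potential makes these curves abnormal. It confines a fraction $r^{-O(1)}$ of all states to curves of length about $r$, with an exponent independent of $m$. The flux of the left invariant form $dy_0\wedge dz$ through such a curve is about $r^{m+2}$. A lower order term in the structure, of strength $\lambda^{-2}$, therefore shifts these eigenvalues appreciably as soon as $r\approx\lambda^{2/m}$. It remains to keep the shift from cancelling in the integral over the center of the group. For this we attach auxiliary groups, which make the total phase stationary and localize the central character. Finally, infinitely many such left invariant structures are placed side by side in one smooth structure.

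The concentration of states on abnormal curves goes back to Montgomery \cite{Mon95}. Propagation along them is studied in \cite{Mel86,Let,CL}, and the appearance of Aharonov--Bohm fluxes in wave traces in \cite{ER}. Our auxiliary arguments adapt standard tools: the harmonic approximation and the Helffer--Sj\"ostrand formula \cite{DS}, and M\"obius inversion.

The examples have very large dimension and are not real analytic. Our gluing uses deformations that are not compactly supported, and we do not obtain an example on a closed manifold.

Section \ref{sec:geom} sets up the operators and proves uniform estimates for them. Section \ref{sec:aux} constructs the auxiliary operators, and Section \ref{sec:ring} treats the one carrying the closed abnormals. They are combined on a nilpotent group in Section \ref{sec:model}. Theorems \ref{thm:main} and \ref{thm:wave} are proved in Section \ref{sec:glue}.

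\section{Sub-Riemannian geometry}\label{sec:geom}

Throughout, $w$ is a large even integer, $m=w-2$, and the step will be $s=w+1$. Constants $C,c>0$ may depend on $w$. The exponents $a,a_1,a_2,\dots$ are \emph{absolute}. The parameter $r$ tends to infinity, and \emph{negligible} means $O(r^{-\infty})$.

\subsection{The sR Laplacian}
Let $E_j$ be spanned by the brackets of length at most $j$ of sections of $E$. The structure is \emph{equiregular} if each $E_j$ has constant rank. Its \emph{step} is the least $j$ for which $E_j$ is the tangent bundle, and $Q=\sum_j j\operatorname{rk}(E_j/E_{j-1})$. The Laplacian is the operator of the form $\int|\nabla^Ef|^2$. Besides H\"ormander's subelliptic estimate we use three known facts.

\begin{itemize}
\item[(L1)] The operator $\cos(t\sqrt\Delta)$ propagates at speed at most one for the sR distance \cite{Mel86}. This also holds under Dirichlet conditions.
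\item[(L2)] For $\lambda\ge1$ one has $e^{-\Delta/\lambda^2}(x,x)\le C\lambda^Q$ on compact sets \cite{JS}. The constant is uniform over $C^\infty$-compact families with fixed ranks of the $E_j$. By domain monotonicity the bound holds for the Dirichlet kernel.
\item[(L3)] On a Carnot group the convolution kernel of $F(\Delta)$ is a Schwartz function, which depends continuously on $F\in\mathcal S(\R)$ \cite{Hul}.
\end{itemize}

\subsection{Blocks}
A \emph{block} consists of a Carnot group $N$, a one form $A$ on $N$ with $dA$ left invariant, and finitely many real functions on $N$, the \emph{potentials}. The form and the potentials are polynomial on $N$. They depend linearly on finitely many real parameters, the \emph{charges}. A complex potential stands for its real and imaginary parts.

For a graded basis $X_j$ of left invariant fields put $\Pi_j=-iX_j+A(X_j)$. Treat the charges as indeterminates. Then the $\Pi_j$, the charges, and the potentials with their iterated left invariant derivatives span a Lie algebra $\mathfrak g$ under $i[\cdot,\cdot]$. In all our examples $\mathfrak g$ is graded, the potentials have degree one, and $\mathfrak g_1$ generates $\mathfrak g$ modulo the charges. The degree of a charge is its \emph{weight}. A \emph{frame} is a basis of $\mathfrak g_1$, and the Hamiltonian $H$ is the sum of the squares of a frame. Unless stated otherwise, the frame consists of the potentials and the $\Pi_j$ of degree one.

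Let $b=(b_1,\dots,b_q)$ be a basis of the potentials and their derivatives, modulo the charges. Together with the charges these span an abelian ideal. The character with given charges and with $b\mapsto\ell\in\R^q$ induces a representation on $L^2(N)$. Let $H_\ell$ be the Hamiltonian in it, and set
\[
\Tr F(H)=\int_{\R^q}F(H_\ell)(e,e)\,d\ell .
\]
Take the Fourier transform along the ideal. It shows that the kernel of $F(\Delta)$ at the identity of $\exp\mathfrak g$ is a constant times the integral of $\Tr F(H)$ over the charges.

By translation, $F(H)(x,x)=F(H_{b(x)})(e,e)$. We call the block \emph{flat} if, for generic charges, $x\mapsto b(x)$ is a diffeomorphism onto $\R^q$ with constant Jacobian $\mathcal J$. In that case
\[
\Tr F(H)=|\mathcal J|\tr F(H).
\]
All our blocks but one are flat. In the exceptional one, a constant depending on $\beta\in\C$ is added to a potential, and $(x,\beta)\mapsto b(x)$ is a diffeomorphism with constant Jacobian $\mathcal J$. Then $\Tr F(H)=|\mathcal J|\int\tr F(H_\beta)\,d\beta$.

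Charges always range over a bounded set and frames over a compact set. We write $\cO(R)$ for $R$ times a noncommutative polynomial in elements of $\mathfrak g$, of bounded degree and with bounded coefficients.

\begin{lem}\label{lem:unif}
If $P=\cO(1)$, then $\|Pf\|\le C\|(1+H)^lf\|$ for some $l$, in every unitary representation with the given charges. Moreover $\Tr(1+H)^{-l}\le C$ for large $l$.
\end{lem}

\begin{proof}
Apply the local subelliptic estimate to the Hilbert space valued function $g\mapsto\pi(g)f$ on the group generated by $\mathfrak g_1$. This gives the first claim. Combined with Sobolev embedding near $e\in N$, it gives $\langle\ell\rangle^{q+1}|f(e)|\le C\|(1+H_\ell)^lf\|$. The second claim follows.
\end{proof}

\begin{lem}\label{lem:band}
Let $H$ act on a fixed $L^2$ space and depend on parameters $\tau$. Suppose that all $\tau$-derivatives of the frame are $\cO(1)$ and that those of $\log|\mathcal J|$ are bounded. Let $\chi\in C_c^\infty(\R)$. Then the derivatives of $\chi(H)$ are bounded in operator norm and in the norm $\Tr|\cdot|$. The function $Z(t,\tau)=\Tr\chi(H)e^{itH}$ satisfies $|\partial_\tau^jZ|\le C_j\langle t\rangle^{|j|}$.

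Moreover there is a constant $C_0$ such that, for any one of the parameters $\tau_1$ and large $t$,
\begin{equation}\label{eq:band}
\int Z(t,\tau)\,\phi(\tau_1)\,e^{i\xi\tau_1}d\tau_1=O(|\xi|^{-\infty}),\qquad|\xi|\ge C_0t,
\end{equation}
whenever $\phi$ is supported in an interval of length $t^{-1/2}$ and $|\phi^{(j)}|\le C_jt^{3j/4}$.
\end{lem}

\begin{proof}
Let $\mathcal S$ be the intersection of the domains of all powers of $H$. In our examples it is the Schwartz space. By Lemma \ref{lem:unif} the derivatives of $H$ act continuously on $\mathcal S$ and on its dual, with uniform bounds in terms of powers of $H$. By the Helffer--Sj\"ostrand formula so do the derivatives of $\chi(H)$. Write $\chi$ as a product of $|j|+1$ compactly supported functions. In each term of $\partial^j\chi(H)$ one factor is not differentiated, and it maps the dual of $\mathcal S$ to $\mathcal S$. So $\partial^j\chi(H)$ is $(1+H)^{-l}$ times a bounded operator, for every $l$.

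Choose a real $f\in C_c^\infty$ with $f(E)=E$ on the support of $\chi$, and put $B=f(H)$. Then $Z=\Tr\chi(H)e^{itB}$, which gives the derivative bounds. Let $C_0=3\sup\|\partial_\tau B\|+1$. Replace $\chi(H)$, $B$ and $\mathcal J$ by their Taylor polynomials in $\tau_1$ of order $l$ at the center of the interval. This changes $Z$ by $O(t^{1-l/2})$. The result is holomorphic, and within $t^{-1/2}$ of the center it is bounded by $C\exp(\frac23C_0t|\im\tau_1|)$. Apply Stokes' formula with an almost analytic extension of $\phi$, in the half plane where $e^{i\xi\tau_1}$ decays. This bounds the integral by $O(t^{-\infty})$, which suffices for $|\xi|\le t^2$. For larger $\xi$, integrate by parts.
\end{proof}

\subsection{Angular momentum}
Suppose that a circle acts on $N$ by graded automorphisms preserving $A$ and $H$. Let $\sR=\sum\sR_jX_j$ be the generating field and put
\[
J=-i\sR=\sum\sR_j\Pi_j-A(\sR).
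\]
The eigenspace $J=n$ is the $n$-th \emph{sector}.

\begin{lem}\label{lem:J}
Suppose that $J=\Phi P(U)+\cO(R)$ with $1\le\Phi\le R^2$. Here $P$ is a polynomial, and $U=\cO(1)$ is a tuple of functions whose left invariant derivatives are $\cO(1/R)$.
\begin{itemize}
\item[(a)] A unit eigenfunction $f$ in the $n$-th sector with eigenvalue at most $E$ satisfies $|n-\Phi\langle P(U)f,f\rangle|\le C_ER$.
\item[(b)] If $b(x)$ is bounded, then some sector with $|n-\Phi P(U(x))|\le CR$ contains an eigenvalue at most $C$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) follows from Lemma \ref{lem:unif}. For (b), take a fixed bump function near $e$ in the representation $\ell=b(x)$ and translate it to $x$. The resulting unit vector has $\langle Hf,f\rangle\le C$ and $\|(J-\Phi P(U(x)))f\|\le CR$. By Chebyshev's inequality, at least half of its mass lies in sectors within $2CR$ of $\Phi P(U(x))$. One of these components has Rayleigh quotient at most $2C$.
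\end{proof}

\section{Auxiliary blocks}\label{sec:aux}

The real jet group $J^k$ has coordinates $x,y_0,\dots,y_k$. Its left invariant fields are $D=\partial_x+\sum_{j<k}y_{j+1}\partial_{y_j}$, of degree one, and $\partial_{y_j}$, of degree $k+1-j$.

\subsection{Gauges}
These blocks measure a single charge $\sigma$. For $k\ge1$, the \emph{gauge} of weight $k+2$ has $N=J^k$, $A=0$ and the potential $b=\sigma(y_0+xy_1)$. Modulo $\sigma$, its derivatives have the basis $b,Db,\dots,D^kb,\sigma x$. For $k=0$ take $N=\R$ and $b=\sigma x$. A gauge is flat, with $|\mathcal J|=c|\sigma|^{\dim N}$. By dilation, its Hamiltonian $H_\sigma$ has eigenvalues $\mu_j|\sigma|^{2/(k+2)}$, where $0<\mu_0\le\mu_1\le\cdots$.

\begin{lem}\label{lem:gauge}
Let $0<\epsilon<1$.
\begin{itemize}
\item[(a)] If $|\sigma|\le2\epsilon$, and $I\subset[0,C]$ is an interval of length at most $\epsilon$, then $\Tr1_I(H_\sigma)\le C\epsilon^c$.
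\item[(b)] There are numbers $\nu_j\ge1$, $e_j$ and $l$, independent of $\epsilon$ and with $\sum|e_j|\nu_j^{-l}<\infty$, such that
\[
\sum_{\nu_j\le1/\epsilon}e_j\Tr F(H_{\nu_j\epsilon\sigma})=|\epsilon\sigma|^{\dim N}F\big(\mu_0|\epsilon\sigma|^{2/(k+2)}\big)
\]
whenever $|\sigma|\ge2\epsilon$ and $F$ vanishes above $\mu_0(2\epsilon)^{2/(k+2)}$.
\end{itemize}
\end{lem}

\begin{proof}
The group of a gauge is Carnot, and $\Tr F(H_\sigma)$ is the Fourier transform of the kernel of $F(\Delta)$ restricted to the center. By (L3),
\[
|\Tr F(H_\sigma)-\Tr F(H_0)|\le C|\sigma|\,\|F\|_{C^l}
\]
for some $l$, when $F$ is supported in a fixed interval. By homogeneity, $\Tr F(H_0)=c\int_0^\infty F(E)E^{c'}dE$ with $c'>-1$. Taking for $F$ a bump of width $\epsilon^{1/(l+1)}$ gives (a).

For (b), put $f(\sigma)=|\sigma|^{\dim N}F(\mu_0|\sigma|^{2/(k+2)})$ and $p_j=(\mu_j/\mu_0)^{(k+2)/2}$. Then $\Tr F(H_\sigma)=c\sum p_j^{-\dim N}f(p_j\sigma)$. This is a multiplicative convolution with a measure on $[1,\infty)$ that has an isolated atom at $1$. With the weight $p^{-l}$ and $l$ large, this atom outweighs the rest of the measure. So a Neumann series gives a convolution inverse $\sum e_j\delta_{\nu_j}$. The terms with $\nu_j>1/\epsilon$ vanish by the support condition.
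\end{proof}

\subsection{Ratio blocks}
These blocks provide eigenvalues that vary rapidly with a ratio of two charges. Take $N=J^k$ with $k\ge1$, $A=0$, and the potentials
\[
\zeta_1y_0-\zeta_2\frac{x^{k+1}}{(k+1)!},\qquad\vartheta\alpha y_k .
\]
The charges $\zeta_1,\zeta_2$ have weight $k+2$, the charge $\alpha$ has weight $2$, and $\vartheta$ is a small constant. The block is flat, with $|\mathcal J|=c|\zeta_1^k\zeta_2\alpha|$. Put $h=\zeta_2/\zeta_1$ and subtract the jet of $hx^{k+1}/(k+1)!$ from $y$. Then
\[
H=(p+L-hY)^2+Y^2+\zeta_1^2y_0^2+\vartheta^2\alpha^2(y_k+q)^2,
\]
where $p=-i\partial_x$, $q=hx$, $Y=-i\partial_{y_k}$ and $L=-i\sum_{j<k}y_{j+1}\partial_{y_j}$. The spectrum depends only on $h$, $|\zeta_1|$ and $|\alpha|$.

\begin{lem}\label{lem:ratio}
For small $\vartheta$ and large $r$ there is $h_0\in[r^{-20},2r^{-20}]$ with the following property. For $(h,\zeta_1,\alpha)$ within $r^{-41}$ of $(h_0,1,1)$, the operator $H$ has a bounded simple eigenvalue $\Lambda$ at distance at least $cr^{-20}$ from the rest of the spectrum. Its derivatives of order $j$ are $O(r^{40j})$. At $(h_0,1,1)$ one has $\partial_h\Lambda\asymp r^2$ and $\partial_{\zeta_1}\Lambda,\partial_\alpha\Lambda=O(1)$.
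\end{lem}

\begin{proof}
Set $\zeta_1=\alpha=1$. Let $H(p,q)$ be the operator in $y$ obtained by dropping $hY$ and treating $p,q$ as numbers. Let $W(p,q)$ be its lowest eigenvalue and $W_0=W(0,0)$. We claim that
\begin{equation}\label{eq:W}
W\ge W_0+c\min(1,p^2+q^2),\qquad W=W_0+c_1p^2+c_2q^2+O(|p,q|^3),\qquad c_1,c_2>0 .
\end{equation}
By Lemma \ref{lem:unif}, a bound on $W$ implies a bound on $p$ and $\vartheta q$, uniformly in $\vartheta$. For $p=0$ the ground state $f_0$ is simple and positive. The function $W(0,q)$ is smooth in $(\vartheta,\vartheta q)$ and even in $\vartheta q$. At $\vartheta=0$ it equals a constant plus $(\vartheta q)^2$. This proves the claim on the line $p=0$ for small $\vartheta$. For general $p$, the form of $H(p,q)-W(0,q)$ on $gf_0$ equals
\[
\int f_0^2\big(|(p+L)g|^2+|Yg|^2\big).
\]
If it vanishes, then $g$ is annihilated by all brackets of $L$ with $Y$. So $g$ is constant and $p=0$. The coefficient $c_1$ is the minimum of $\int f_0^2(|1+Lg|^2+|Yg|^2)$, which is positive for the same reason. The symmetry $y\mapsto-y$ excludes a term $pq$. This proves \eqref{eq:W}.

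Now let $f_0$ be the ground state of $H(0,0)$ and $G$ the reduced resolvent at $W_0$. Put $V=2pL+2\vartheta^2qy_k$. By reality and parity, $L$, $y_k$, $Y$ and $LY$ have zero expectation in $f_0$, and $\langle GLf_0,y_kf_0\rangle=0$. So for the operators $p,q$ second order perturbation theory gives
\[
\mathcal N:=c_1p^2+c_2q^2=p^2+\vartheta^2q^2-\langle GVf_0,Vf_0\rangle .
\]
The eigenvalues of $\mathcal N$ are $(2j+1)\sqrt{c_1c_2}\,h$. Split states by a quadratic partition of unity in $\mathcal N/\sqrt h$. The double commutators with $p,q$ are $O(h^{5/4})$, so the localization error is $O(h^{5/4})(H+1)$.

Consider first the range of $\mathcal N\ge\sqrt h$. Since $H$ is quadratic in $(p,q)$, it is the anti-Wick quantization of $H(p,q)$ up to $O(h)(H+1)$. States in this range have at least half of their coherent state mass in $\{c_1p^2+c_2q^2\ge\sqrt h/2\}$. So $H\ge W_0+c\sqrt h$ there, by \eqref{eq:W}.

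On the range of $\mathcal N\le2\sqrt h$ we have $p,q=O(h^{1/4})$. Write $f=g(x)f_0+f^\perp$ and complete the square in $f^\perp$. This gives
\[
\langle(H-W_0)f,f\rangle\ge(1-Ch^{1/4})\langle\mathcal Ng,g\rangle+ch^{1/4}\|f^\perp\|^2-Ch^{5/4}\|f\|^2 .
\]
The trial functions $gf_0-GVgf_0$ give the matching upper bound. By min-max, for $j\le h^{-1/8}$ the $j$-th eigenvalue of $H$ is
\[
W_0+(2j+1)\sqrt{c_1c_2}\,h+O\big((j+1)h^{5/4}\big).
\]
Take $j=\lfloor r^2\rfloor$ and choose $h_0$ by the mean value theorem. Lemma \ref{lem:band} applies in the parameters $(\log h,\zeta_1,\alpha)$. Together with the spectral gap it gives the remaining claims.
\end{proof}

\subsection{The wall}
The eigenvalues of a gauge increase with the size of the charge. We also need an eigenvalue that decreases in several charges.

\begin{lem}\label{lem:wall}
There is a flat block whose charges are constant multiples of variables $\alpha,\gamma,\zeta,\omega$ of weights $2,w-2,w,w+1$, with the following property. Near $(1,1,1,1)$ it has a smooth eigenvalue $\Lambda$ such that
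\begin{equation}\label{eq:wall}
\partial_\alpha\Lambda<0,\qquad\partial_\omega\Lambda<0,\qquad\partial_\gamma\Lambda<0,\qquad\partial_\gamma\Lambda+\partial_\zeta\Lambda<0 .
\end{equation}
Moreover, let the signs of the four variables be changed in any of the $16$ ways. Then, near this point, $\Lambda$ is either an isolated eigenvalue of constant multiplicity or stays away from the spectrum.
\end{lem}

\begin{proof}
\emph{The group.} Let the circle act on letters $z,y\in\C$ with spins $1,-w$. Consider the words
\[
z\bar z,\qquad z^wy,\qquad z^jy^k\bar z^j\bar y^k\quad\big(j,k\ge1,\ 2j+2k\in\{w-2,w\}\big).
\]
Each has total spin zero, and no proper segment of it does. To a word $W=x_1\cdots x_l$ attach the matrix $T_W(z,y)=\sum_jx_jE_{j-1,j}$ of size $l+1$. Let $\mathfrak n_0$ be the real Lie algebra generated by the matrices $\bigoplus_WT_W(z,y)$, taken modulo the corner entries $E_{0l}$. It is Carnot of step at most $w$. The circle acts by conjugation with diagonal matrices, and its generator $\mathsf r$ is an invertible derivation of $\mathfrak n_0$.

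Let $A_W$ be the corner entry of $-g^{-1}dg$, where $g$ is represented by a matrix with zero corner. It is rotation invariant, and $dA_W$ is left invariant of weight $l$. The left invariant components of the generating field are $\sR=g^{-1}\mathsf r(g)$. Suppose that $\sR$ is the element $(z,y)$ of the first layer. Solving along the first row of the matrix then gives $-A_W(\sR)=c_WW(z,y)$, with $c_W\neq0$.

We enlarge $\mathfrak n_0$ so that its center lies in the top layer. Let $\mathcal M$ be the complexified enveloping algebra of $\mathfrak n_0$, graded so that $1$ has degree one, and truncated above degree $w$. Put $\mathfrak n=\mathfrak n_0\ltimes\mathcal M$, and give $1\in\mathcal M$ a spin so large that $\mathsf r$ remains invertible. Then $\mathfrak n$ is Carnot of step $w$. An element of $\mathfrak n_0$ of degree less than $w$ does not commute with $1\in\mathcal M$. An element of $\mathcal M$ of degree less than $w$ does not commute with $\mathfrak n_0$. So the center of $\mathfrak n$ is its top layer. We use rotation invariant frames.

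\emph{The block.} Let $R$ be large. The potentials are the components of $\omega\sR/R$ in degree $w$. We have $X\sR=\mathsf rX+[\sR,X]$ for left invariant $X$. By the property of the center, the derivatives of the potentials span all components of $\omega\sR/R$. The map $g\mapsto\sR(g)$ is triangular with invertible diagonal, so the block is flat.

For $x=(z,y)$ and small $\epsilon>0$ put $P=P_0+\epsilon P_1$, where
\[
P_0=|z|^2|y|^2|x|^{w-6}(\gamma-\zeta|x|^2),\qquad P_1=\alpha|z|^2+\omega\re(z^wy).
\]
Let $A$ be the real combination of the real and imaginary parts of the $A_W$ for which $-A(\sR)=R^{3/2}P(x/R)$ when $\sR$ lies in the first layer and has components $x$. Its coefficients stay bounded as $R\to\infty$. Let $U$ be the $(z,y)$ component of $\sR/R$. By homogeneity of the $A_W$ we have $J=R^{3/2}P(U)+\cO(R)$, so Lemma \ref{lem:J} applies.

\emph{The eigenvalue.} Write
\[
\alpha=e^{s_1},\quad\omega=e^{s_2},\quad\gamma=e^{s_3+s_4},\quad\zeta=e^{s_4},\qquad(s_j)\in[-1,\epsilon^2]^4 .
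\]
At the origin, $P_0$ attains its maximum $\Theta>0$ on a torus $|z|=|y|=\mathrm{const}$. Choose $x_*$ on this torus with $z^wy>0$, and let $P_*$ be the value of $P(x_*)$ at the origin. We claim that on each face $s_j=-1$ of the box,
\begin{equation}\label{eq:face}
P(x)\le P_*-c\epsilon+C\epsilon^2(1+|x|)^{2w+2}\qquad\text{for all }x .
\end{equation}
For $j=3,4$ we have $P_0\le\Theta/2$, and $\epsilon|P_1|\le\Theta/4+C\epsilon^2|P_1|^2$. For $j=1,2$, note that $\max(P_0,0)$ increases with $s_3$ and $s_4$. Hence $P_0\le\Theta+C\epsilon^2$ everywhere, and $P_0\le\Theta-c$ outside a small fixed neighborhood of the torus. Outside this neighborhood we argue as before. Inside it, $P_1$ is smaller than its value at $x_*$ and the origin by a constant. This proves \eqref{eq:face}.

Let $\Lambda_n$ be the lowest eigenvalue in the $n$-th sector. Lemma \ref{lem:J}(b) gives $n=R^{3/2}P_*+O(R)$ with $\Lambda_n\le E_0$ at the origin, where $E_0$ is independent of $\epsilon$ and $R$. Take $\epsilon$ small and then $R$ large. By Lemmas \ref{lem:unif} and \ref{lem:J}(a) and by \eqref{eq:face}, $\Lambda_n>E_0+5$ on the faces $s_j=-1$.

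Choose a smooth $\phi>0$ with $\phi'>0$, $\phi(0)=1$ and $\phi(\epsilon^2)=E_0+5$. Then $\Lambda_n+\sum\phi(s_j)$ has an interior minimum in the box. By Lemma \ref{lem:band}, $\Lambda_n$ is locally the lowest eigenvalue of a smooth family of matrices, hence semiconcave. So it is differentiable at the minimum, with all $\partial_{s_j}\Lambda_n<0$. The same inequalities hold at all nearby points of differentiability.

Consider the direct sum of the $16$ operators with changed signs. On an open dense set its eigenvalues below $E_0+6$ have locally constant multiplicity, and so are smooth. Choose a point of this set near the minimum, and rescale the four variables so that it becomes $(1,1,1,1)$. The inequalities $\partial_{s_j}\Lambda_n<0$ are then \eqref{eq:wall}.
\end{proof}

\section{The ring block}\label{sec:ring}

\subsection{Definition and normal form}
Let $N$ be the complex jet group with base coordinate $z$ and with $w+2$ jets
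\[
y=y^0,\ y^1,\ \dots,\ y^w,\ y'\ \in\C^{m+1}.
\]
Its first layer is spanned by the real and imaginary parts of the total derivative $D$ in $z$, and of the derivatives in $y^l_m$ and $y'_m$. The circle acts with spin $1$ on $z$, spin $-j-1$ on $y^l_j$, and spin $w-j$ on $y'_j$. The potentials are
\[
b=\kappa(zy_0-r^w\beta),\qquad b^l=\zeta y^l_0-\eta y^{l-1}_0\quad(1\le l\le w),\qquad b'=\zeta y'_0-\kappa z^w/w! ,
\]
and
\begin{equation}\label{eq:A}
A=\re\big((\zeta y_0^w-\hbar^2\gamma y_0)\,dz\big)+\frac{K_0}{r}\,\alpha A_2 .
\end{equation}
Here $A_2$ is the combination of $\im\bar z\,dz$, $\im\bar y_m\,dy_m$ and $\im\bar y'_m\,dy'_m$ for which
\[
-A_2(\sR)=|z|^2-4|y'_m|^2+\varepsilon|y_m|^2 .
\]
The constants $\varepsilon$ and $K_0$ are fixed below. The charges $\zeta$, $\eta$ and $\hbar^2\gamma$ have weight $w$. The charge $\kappa$ has weight $w+1$, and $\alpha$ has weight $2$.

The potential $b$ confines states to the curves described in the introduction. The chain $b^l$ produces a tiny flux that is balanced against the term $\hbar^2\gamma$. The potential $b'$ and the form $A_2$ serve to keep $\beta$ away from zero.

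Modulo the charges, the derivatives of the potentials have the basis $D^jb$, $D^jb^l$, $D^jb'$ for $0\le j\le m$, together with $u=\kappa z$ and $v=\kappa y_m$. We work near $\kappa=1/r$ and $\zeta=\alpha=1$, where $|\mathcal J|\asymp r^{-2}$. Put
\[
\rho=\eta/\zeta,\qquad\theta=r^{w-1}(\rho^w\zeta-\hbar^2\gamma),\qquad\Upsilon=r^{1-w}y_0 .
\]
From $D^jb=\kappa(jy_{j-1}+zy_j)$ for $j\ge1$ we get $\Upsilon=\cO(1)$. At $\kappa=1/r$ we have more precisely
\begin{equation}\label{eq:Ups}
\Upsilon=(-u)^mv/m!+\cO(1/r),\qquad u\Upsilon=\beta+r^{1-w}b .
\end{equation}
Also
\[
\zeta y_0^w-\hbar^2\gamma y_0=\theta\Upsilon+\sum_l\rho^{w-l}b^l .
\]

Given $\rho_0\in[0,1]$, we use the following frame. It contains the potentials and the momenta along $\partial_{y'_m}$ and along $\sum_{k\ge l}\rho_0^{k-l}\partial_{y^k_m}$ for $0\le l\le w$. It also contains the momenta along $D$, with $\re(\sum_l\rho_0^{w-l}b^l\,dz)$ subtracted from $A$. Put
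\[
\tau=(r\kappa,\rho,\zeta,\alpha),\qquad\tau^0=(1,\rho_0,1,1).
\]
We pass to the coordinates $z$, $y$, $\tilde y^l_j=D^jb^l/\zeta$ and $\tilde y'_j=D^jb'/\zeta$.

In these coordinates the parameters enter the frame only through the potentials, the terms $\theta\Upsilon$, $\rho^{w-l}b^l$, $\rho^k\partial_{\tilde y^l_m}$ and $u\zeta^{-1}\partial_{\tilde y'_m}$, and the components $\alpha z/r$, $\alpha y_m/r$, $\alpha y'_m/r$ of the last term of \eqref{eq:A}. Apart from the factor $\theta$, all of these are $\cO(1)$. So Lemma \ref{lem:band} applies to the parameters $(\theta,\tau)$, for $\tau$ near $\tau^0$ and $|\theta|\le r^{w-1}$, uniformly in $r$ and $\rho_0$. We write $Z(t,\theta,\tau)=\Tr\chi(H)e^{itH}$.

At $\tau=\tau^0$ the operator does not depend on $\rho_0$. It depends on $\theta$ only through the form $\theta\re(\Upsilon dz)$. The substitution $(y,\beta)\mapsto(-y,-\beta)$ shows that $Z(t,\theta,\tau^0)$ is even in $\theta$.

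For all values of the charges, $Z$ is also unchanged by each of
\begin{equation}\label{eq:flips}
\alpha\mapsto-\alpha,\qquad(\gamma,\zeta,\eta)\mapsto-(\gamma,\zeta,\eta),\qquad\kappa\mapsto-\kappa .
\end{equation}
For the first, use complex conjugation and change the signs of $\beta$ and of all $y^l$. For the second, change the signs of $\beta$, of all $y^l$ and of $y'$. For the third, change the sign of $y'$.

\subsection{Dependence on the flux}
In the next lemma $\tau=\tau^0$, and $H_\theta$ denotes the Hamiltonian at the given $\theta$.

\begin{lem}\label{lem:convex}
The constants $\varepsilon,K_0$ can be fixed so that the following holds. For all large $r$ there is a bounded $E_*$ such that $G(\theta)=\Tr(E_*-H_\theta)_+$ satisfies
\[
G(\delta)+G(-\delta)-2G(0)\ge cr^{-2}\delta^{3/2}-C\delta^2,\qquad0<\delta<c .
\]
\end{lem}

\begin{proof}
\emph{Step 1: a minimizer with $\beta$ away from zero.} Let $\theta=0$. We first check that all $\sR_j$ are $\cO(r)$. For the jet $y$ they are multiples of $y_m$ and of $(j+1)y_j+zy_{j+1}=D^{j+1}b/\kappa$. For the other jets they are combinations of these and of $y'_m$, $\tilde y_j$ and $z\tilde y_{j+1}$. Since $y'_m=ru^2/2+\cO(1)$, we obtain for $r\ge K_0$
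\[
J=K_0r\,P(u,v)+\cO(r),\qquad P=|u|^2-|u|^4+\varepsilon|v|^2 .
\]
The implied constants are independent of $K_0$ and of $\varepsilon\le1$.

Let $\Lambda_n$ be the lowest eigenvalue in the $n$-th sector, minimized over $\beta$. The minimum is attained, by \eqref{eq:Ups} and Lemma \ref{lem:unif}. Apply Lemma \ref{lem:J}(b) at a point where $|u|^2=1/2$, $|v|=1$ and the other basis functions vanish. It gives $n_0=K_0r(\frac14+\varepsilon)+O(r)$ with $\Lambda_{n_0}\le E_0$.

By considering $|u|\ge\frac14$ and $|u|\le\frac14$ separately we see that
\[
P\le\tfrac14+2\varepsilon^2|v|^4+C|u^{m+1}v|^2 .
\]
By \eqref{eq:Ups} and Lemma \ref{lem:J}(a), an eigenvalue at most $E_0+1$ in a sector $n\ge n_0$ therefore requires
\[
\varepsilon\le C\big(\varepsilon^2+K_0^{-1}+|\beta|^2+r^{-2}\big).
\]
Fix $\varepsilon$ small and then $K_0$ large. Then such an eigenvalue requires $|\beta|\ge c$. By Lemma \ref{lem:J}(a) it also requires $n\le Cr$. So $\Lambda_n$ rises from at most $E_0$ to above $E_0+1$ within $Cr$ steps. Hence there is $n\ge n_0$ with
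\begin{equation}\label{eq:incr}
\Lambda_n\le E_0+1,\qquad\Lambda_{n+1}\ge\Lambda_n+c/r .
\end{equation}
Put $E_*=\Lambda_n$. Let $f$ be a minimizing unit eigenfunction, at $\beta=\beta_*$. Then $c\le|\beta_*|\le C$.

\emph{Step 2: $f$ carries a current.} Let $\Pi_1,\Pi_2$ be the frame elements along $\re z$ and $\im z$. Put
\[
\mathbf j=2\re(\bar f\,\Pi_1f)+2i\re(\bar f\,\Pi_2f),\qquad I=\int\Upsilon\,\mathbf j .
\]
The function $g=u(|u|^2+r^{-2})^{-1/2}$ has spin one, so $gf$ lies in the sector $n+1$. Since $f$ is an eigenfunction,
\[
\langle(H-\Lambda_n)gf,gf\rangle=\int|\nabla g|^2|f|^2+\frac1r\im\int\frac{\bar u\,\mathbf j}{|u|^2+r^{-2}} .
\]
The second identity in \eqref{eq:Ups} and $|\beta_*|\ge c$ give $(|u|^2+r^{-2})^{-1}\le C(|\Upsilon|^2+|b|^2)$. It follows that $|\nabla g|^2$, $1-|g|^2$ and $\bar u(|u|^2+r^{-2})^{-1}-\Upsilon/\beta_*$ are all bounded in modulus by functions that are $\cO(r^{-2})$. By Lemma \ref{lem:unif},
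\[
\Lambda_{n+1}-\Lambda_n\le C|I|/r+O(r^{-2}).
\]
Now \eqref{eq:incr} gives $|I|\ge c$.

\emph{Step 3: convexity.} For $\varpi\in\C$ with $|\varpi|$ near $1$, let $f_\varpi$ be the unit vector obtained from $f$ by the substitution $y\mapsto y/\varpi$, the other new coordinates being fixed. It lies in the $n$-th sector. Its energy for $\beta=\varpi\beta_*$ is
\[
e(|\varpi|)+\theta\re(\varpi I)+O(\theta^2).
\]
The substitution affects only $b$, $\Upsilon$ and the momenta along $y_m$, so $e$ has bounded second derivative. Also $e\ge E_*=e(1)$ by minimality. Hence $e(|\varpi|)\le E_*+C(|\varpi|-1)^2$.

For each $\beta$ let $\mathcal P$ be the spectral projector of $H_0$ on $[0,E_*)$. It annihilates the $n$-th sector, so its range is orthogonal to $f_\varpi$. We use $\mathcal P$ and $\mathcal P+|f_\varpi\rangle\langle f_\varpi|$ as trial projectors for $\tr(E_*-H_{\pm\delta})_+$. The terms of $\tr\mathcal PH_{\pm\delta}$ linear in $\delta$ cancel in the sum. So for every $\beta$ the second difference of $\tr(E_*-H_\theta)_+$ is at least $-2\delta^2\tr\mathcal P|\Upsilon|^2$. For $\beta=\varpi\beta_*$ we may add to this
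\[
\big(\delta|\re(\varpi I)|-C(|\varpi|-1)^2-C\delta^2\big)_+ .
\]
This is at least $c\delta$ on a set of $\beta$ of measure $c\sqrt\delta$. Integrate against $|\mathcal J|\,d\beta$ and use Lemma \ref{lem:unif}.
\end{proof}

Fix $\chi\in C_c^\infty(\R)$ equal to $1$ on $[0,E_0+1]$. Fix $\phi\in C_c^\infty(-1,1)$, nonnegative and equal to $1$ near $0$.

\begin{prop}\label{prop:packet}
For all large $r$ there are $t\in[r^{1000},r^{8000}]$, $\nu\in[1,rt]$ and $|\theta_0|\le r^{-4000}$ with the following property. Let $\ell=t^{-2/3}$, $\rho_0\in[0,1]$ and $t/\nu\le K\le rt/\nu$. Then there are $\theta^*\in[\nu/2,2\nu]$ and $\tau^*\in[-C_0t,C_0t]^4$ such that
\begin{equation}\label{eq:packet}
\Big|\int Z(t,\theta,\tau)\;\phi\Big(\frac{\theta-\theta_0}{K\ell}\Big)\prod_{j=1}^4\phi\Big(\frac{\tau_j-\tau_j^0}{\ell}\Big)\,e^{i(\theta^*\theta+\tau^*\cdot\tau)}\,d\theta\,d\tau\Big|\ge r^{-a_1}.
\end{equation}
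\end{prop}

\begin{proof}
Let $\delta=r^{-4000}$, and let $Z_2(t)$ be the second difference of $Z(t,\cdot,\tau^0)$ at $0$ with step $\delta$. By Lemma \ref{lem:band}, $|Z_2(t)|\le C\min(1,\delta^2\langle t\rangle^2)$. For $E\ge0$, the function $(E_*-E)_+$ is $\chi(E)$ times a function whose Fourier transform is $O(\langle t\rangle^{-2})$. So Lemma \ref{lem:convex} gives
\[
\int|Z_2(t)|\langle t\rangle^{-2}dt\ge cr^{-2}\delta^{3/2}.
\]
The ranges $|t|\le\delta^{-1/4}$ and $|t|\ge\delta^{-2}$ contribute $O(\delta^{7/4})$. Hence $|Z_2(t)|\ge\delta^{7/4}$ for some $t$ between them. By complex conjugation we may take $t>0$.

Cut $Z(t,\cdot,\tau^0)$ off smoothly at $|\theta|\approx r^{w-2}$ and decompose it dyadically in frequency. Frequencies below $1$ contribute $O(\delta^2)$ to $Z_2$. Frequencies above $rt$ are negligible, by Lemma \ref{lem:band}. So some piece, with frequencies of one sign and of size in $[\nu/2,2\nu]$, has modulus at least $\delta^2$ at some $\theta_0\in\{0,\pm\delta\}$. Since $Z$ is even in $\theta$, we may choose the sign of the frequencies.

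The convolution kernel defining this piece is concentrated at the scale $1/\nu\le t^{-1/3}K\ell$. So we may insert the factor $\phi((\theta-\theta_0)/K\ell)$ with negligible error. Next insert the cutoffs in $\tau$ and recover the value at $\tau^0$ by Fourier inversion. By \eqref{eq:band} the frequencies outside $[-C_0t,C_0t]^4$ are negligible. We have written a number of modulus at least $\delta^2/2$ as a superposition of the integrals in \eqref{eq:packet}, of total mass $O(\nu t^4)$. One of them satisfies \eqref{eq:packet}.
\end{proof}

\section{Left invariant structures}\label{sec:model}

We now couple the blocks through a common center $\R^6$. Its dual has coordinates
\[
\cc=(\alpha,\gamma,\zeta,\eta,\omega,\kappa),\qquad\text{of weights }\ 2,\ w-2,\ w,\ w,\ w+1,\ w+1 .
\]
The charges of each block are taken to be linear functions of $\cc$, as follows.
\begin{itemize}
\item We take the ring block with $\hbar=1$, and the wall.
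\item We take two ratio blocks. The first has $(\zeta_1,\zeta_2)=(\zeta,\epsilon_1\eta+\epsilon_2\zeta)$. The second has $(\zeta_1,\zeta_2)=(\omega,\epsilon_3\kappa+\epsilon_4\omega)$.
\item For each of the eight forms $\sigma\in\{\alpha,\gamma,\zeta,\zeta\pm\eta,\omega,\omega\pm\kappa\}$ we take one \emph{free} gauge with charge $\epsilon_\sigma\sigma$, and $k_0$ \emph{fixed} gauges with charge $\sigma$.
\end{itemize}
The \emph{free couplings} are the $\epsilon_j$, the $\epsilon_\sigma$, and the coefficient of $\alpha A_2$ in \eqref{eq:A}. They lie in $[-1,1]$. These data define a nilpotent group, a central extension by $\R^6$ of a Carnot group $\mathcal Q$ that does not depend on the free couplings.

An \emph{admissible structure} is a choice of the free couplings, of $\rho_0\in[0,1]$, and of a coefficient $g_j\in[1/2,C_*]$ for each block. Its Laplacian corresponds to $\sum g_jH_j$. Admissible structures form a compact family.

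Every coupling respects the weights, except that the term $\gamma y_0\,dz$ in \eqref{eq:A} couples a charge of weight $w$ to $\gamma$. Dilating by $\lambda$ therefore gives
\begin{equation}\label{eq:dil}
F(\Delta/\lambda^2)(e,e)=c\,\lambda^Q\int_{\R^6}\Tr F\Big(\sum g_jH_j\Big)\,d\cc\qquad\text{with }\hbar=1/\lambda ,
\end{equation}
where $\Tr$ is the product of the traces of the blocks.

\begin{thm}\label{thm:model}
One can fix $k_0$, $C_*$ and $\chi_0\in C_c^\infty(0,\infty)$ so that the following holds. For every large $r$ there are an admissible structure and numbers $\lambda\in[r^{w/2-a},r^{w/2+a}]$ and $T\in[r,r^a]$ such that
\[
\big|F_T(\Delta/\lambda^2)(e,e)\big|\ge r^{-a}\lambda^Q,\qquad F_T(E)=\chi_0(E)e^{iTE}.
\]
\end{thm}

\begin{proof}
Let $\epsilon=r^{-c}$, with $c>0$ so small that $\epsilon^{-8(l+w+1)}\le r$. Here $l$ is the largest of the exponents in Lemma \ref{lem:gauge}(b). The number $k_0$ is fixed in Step 3, independently of a large constant $M$ that is chosen after it.

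\emph{Step 1: the packet.} Take $t,\nu,\theta_0,\ell$ from Proposition \ref{prop:packet} and put
\[
K=Mt/\nu,\qquad\hbar^2=Kr^{1-w},\qquad\rho_0^w=(K+\theta_0)r^{1-w}.
\]
Then $\lambda=1/\hbar$ lies in the stated range, and $1/r\le\rho_0\le1/2$. At the point
\[
\cc_0=(1,1,1,\rho_0,1,1/r)
\]
we have $\theta=\theta_0$ and $\tau=\tau^0$.

Multiply the test function in \eqref{eq:packet} by $\phi((\omega-1)/\ell)$ and by the Jacobian of $\cc\mapsto(\theta,\tau,\omega)$. This gives a function $\mathcal W(\cc)$, supported within $Cr\ell$ of $\cc_0$, with
\begin{equation}\label{eq:signal}
\Big|\int Z\,\mathcal W\,d\cc\Big|\ge r^{-a_2}.
\end{equation}
Use the coordinates $(\alpha,\gamma,\zeta,\omega,\rho,\kappa/\omega)$, and put $M'=K\theta^*/t\in[M/2,2M]$. The gradient of the phase of $\mathcal W$ at $\cc_0$ is
\begin{equation}\label{eq:grad}
t\,\big(O(1),\ -M',\ M'+O(1),\ O(1),\ O(Mr),\ O(r)\big).
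\end{equation}

\emph{Step 2: matching the phase.} For each block other than the ring choose an eigenvalue $\Lambda_j(\cc)$ near $\cc_0$. For the gauges take the ground state, with $\epsilon_\sigma=\epsilon$ in the free ones. For the ratio blocks and the wall take the eigenvalues of Lemmas \ref{lem:ratio} and \ref{lem:wall}. We claim that there are times $t_j\in[t,CMt]$ and couplings $\epsilon_1,\dots,\epsilon_4$ for which the gradient of $\sum t_j\Lambda_j$ at $\cc_0$ equals \eqref{eq:grad}.

Take $t_j=t$ except for the wall and for one fixed gauge for each of $\alpha,\gamma,\zeta,\omega$. These five blocks do not contribute to the last two components. The ratio blocks have $h=\epsilon_1\rho+\epsilon_2$ and $h=\epsilon_3\kappa/\omega+\epsilon_4$. Since $\partial_h\Lambda\asymp r^2$, we can choose $\epsilon_1,\epsilon_3=O(M/r)$ to match the last two components. Then we choose $\epsilon_2,\epsilon_4$ so that $h=h_0$ at $\cc_0$.

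The blocks with time $t$ contribute $O(t)$ to the first four components, with a constant independent of $M$. Let $\Lambda$ be the eigenvalue of the wall. By \eqref{eq:wall} there is $c_*$ with $\max(\partial_\zeta\Lambda,0)<c_*<-\partial_\gamma\Lambda$. Give the wall the time $M't/c_*$. What remains to be matched in each of the first four components then lies between $cMt$ and $CMt$, provided $M$ is large. The four distinguished gauges supply it. This proves the claim.

\emph{Step 3: localization.} Let $E_0'$ denote the energy variable of the ring, $E_\sigma$ those of the free gauges, and $E_j$ the others. Let $\chi_j$ be a bump of width $r^{-21}$, equal to $1$ near $\Lambda_j(\cc_0)$. On the support of $\mathcal W$ it equals $1$ on $\Lambda_j$ and vanishes on the rest of the spectrum. Put
\[
F=\chi(E_0')e^{itE_0'}\cdot F_1\big((E_\sigma)_\sigma\big)\,e^{it\sum_\sigma E_\sigma}\cdot\prod_j\chi_j(E_j)e^{it_jE_j}.
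\]
The ground state energies of six of the free gauges are coordinates near $\cc_0$. So we can choose $F_1$ with the following two properties. First, when evaluated at the ground state energies, $F_1$ vanishes unless each $|\sigma(\cc)|$ is within $Cr\ell$ of $|\sigma(\cc_0)|$. Second, evaluate the factors of $F$ other than the first at the chosen eigenvalues, and multiply by their Jacobians and multiplicities. Near $\cc_0$ the result is exactly $\mathcal W(\cc)$.

The linear parts of the phases agree by Step 2. All higher derivatives of order $j$ of the phases are $O(tr^{42j})$, and the product of the Jacobians is at least $cr^{-41}$. Since $t\ge r^{1000}$, we get
\begin{equation}\label{eq:F1}
|\partial^jF_1|\le C_j\,r^{a_3}\,t^{3|j|/4}.
\end{equation}

Let $\mathcal T(F)=\int\Tr F(H_{\mathrm{ring}},\dots)\,d\cc$, with $F$ evaluated on the commuting Hamiltonians of the blocks. Apply Lemma \ref{lem:gauge}(b) in each of the eight free gauges. This gives a linear combination $\mathcal T^\sharp$ of the numbers $\mathcal T(F)$ for various couplings $\epsilon_\sigma\in[0,1]$. The sum of the moduli of its coefficients is at most $Cr$. We compute $\mathcal T^\sharp$.

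The integrand vanishes unless all $|\sigma|\le2$. Suppose that some $|\sigma|<2\epsilon$. Then each of the $k_0$ fixed gauges for $\sigma$ contributes a factor $O(\epsilon^c)$, by Lemma \ref{lem:gauge}(a). The other traces are bounded by Lemma \ref{lem:unif}. So this region contributes $O(r^{a_3+1}\epsilon^{ck_0})$. We fix $k_0$ so that this is $o(r^{-a_2})$.

Where all $|\sigma|\ge2\epsilon$, the combination retains only the ground states of the free gauges. The integrand is then supported near the $16$ points $S\cc_0$. Here $S$ changes the signs of $\alpha$, $\gamma$, $(\zeta,\eta)$ and $(\omega,\kappa)$ independently. The gauges and the ratio blocks are insensitive to $S$. By Lemma \ref{lem:wall},
\[
\mathcal T^\sharp=c\sum_Sn_S\int Z(S\cc)\,\mathcal W(\cc)\,d\cc+o(r^{-a_2}),
\]
with integers $n_S\ge0$ and $n_{\mathrm{id}}\ge1$.

If $S$ changes the signs of $\gamma$ and $\zeta$ in the same way, then $Z(S\cc)=Z(\cc)$ by \eqref{eq:flips}. Otherwise $Z(S\cc)=Z(t,\theta',\tau)$, where $\theta'=2r^{w-1}\rho^w\zeta-\theta$. In that case use $(\theta',\tau,\omega)$ as coordinates. The phase of $\mathcal W$ is then linear in $\zeta$, with frequency at least $(M/2-C_0)t$. For large $M$ the integral is negligible by \eqref{eq:band}. Hence $|\mathcal T^\sharp|\ge cr^{-a_2}$ by \eqref{eq:signal}. For some choice of the free couplings, therefore,
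\begin{equation}\label{eq:TF}
|\mathcal T(F)|\ge cr^{-a_2-1}.
\end{equation}

\emph{Step 4: passing to one Laplacian.} By \eqref{eq:F1}, the Fourier transform $\hat F$ is negligible at distance more than $t^{4/5}$ from the vector of chosen times. Moreover $\|\hat F\|_{L^1}\le r^{a_4}$. Indeed $F_1$ has only eight variables, and each other factor has a Fourier transform of bounded $L^1$ norm.

Let $\varsigma(\mathbf t)$ be a smooth cutoff at the scale $t^{4/5}$ around the vector of times, and let $t_0$ be the component of $\mathbf t$ belonging to the ring. On the support of $\varsigma$ the ratios $g_j=t_j/t_0$ lie in $[1/2,C_*]$, for a constant $C_*$ depending on $M$. Choose $\chi_0\in C_c^\infty(0,\infty)$ equal to $1$ at all values $\sum g_jE_j$ for which $E\ge0$ lies in a small fixed neighborhood of the support of $F$. This is possible because the energies of the fixed gauges are bounded below there. For $E\ge0$ we then have, with a suitable normalization of $\hat F$,
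\[
F(E)=\int\varsigma(\mathbf t)\hat F(\mathbf t)\,F_{t_0}\Big(\sum g_jE_j\Big)\,d\mathbf t+O\big(r^{-\infty}\langle E\rangle^{-\infty}\big).
\]
Near the support of $F$ this is Fourier inversion. Away from it both sides are negligible, by integration by parts in $\mathbf t$.

Take traces and integrate over $\cc$. The error is negligible by (L2) and \eqref{eq:dil}. By \eqref{eq:TF}, some $\mathbf t$ has
\[
\Big|\int\Tr F_{t_0}\Big(\sum g_jH_j\Big)d\cc\Big|\ge cr^{-a_2-a_4-1}.
\]
With $T=t_0$, the theorem follows from \eqref{eq:dil}.
\end{proof}

\section{Weyl law and wave trace}\label{sec:glue}

\subsection{Varying the couplings}
Write the underlying manifold as $\R^d=\mathcal Q\times\R^6$, with exponential coordinates on $\mathcal Q$. Given an $\R^6$-valued one form $\mathcal A$ on $\mathcal Q$, put $\tilde X=X+\mathcal A(X)$ for left invariant $X$. An admissible structure is spanned by the $\tilde X$ of degree one, for a form $\mathcal A$ that is affine in the free couplings and has $d\mathcal A$ left invariant. Each free coupling contributes a scalar form times a central field of some weight.

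\begin{lem}\label{lem:flex}
For each free coupling there are a first layer coordinate $x$ on $\mathcal Q$ and scalar forms $\mathcal A[f]$, depending linearly and locally on a function $f(x)$, with the following properties. The form $d\mathcal A[1]$ is the contribution of this coupling to $d\mathcal A$. If the free couplings are replaced by arbitrary functions $f$ in this way, the resulting distribution is equiregular of step $w+1$, and the ranks of the $E_j$ do not depend on the functions.
\end{lem}

\begin{proof}
We first choose $\mathcal A[f]$ so that $d\mathcal A[f](X,X')=0$ whenever $\deg X+\deg X'$ is less than the weight of the central field. In weight two there is no condition, and we take $f(x)\mathcal A[1]$ with any first layer coordinate $x$.

In higher weight, $x$ is the base coordinate of the jet group $J^k$ of the block. Regard the derivatives of the potential $b$ as left invariant fields on $\mathcal Q$. For a free gauge, let $\mathcal A[f]$ take the value $D^j\big(f(x)(y_0+xy_1)\big)$ on $D^jb$ and the value $xf(x)$ on $\sigma x$. For a ratio block, let it take the value $-\partial_x^j\big(f(x)x^{k+1}\big)/(k+1)!$ on $D^jb$, where $b$ is the first potential. In both cases it vanishes on the other basis fields.

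For $X$ in the Lie algebra of $J^k$ and $X'$ a derivative of a potential, $d\mathcal A[f](X,X')=X\mathcal A[f](X')-\mathcal A[f]([X,X'])$. This vanishes on $(D,D^jb)$ for $j<k$, on $(\partial_{y_l},D^jb)$ for $l>j$, and on $(\partial_{y_l},\sigma x)$. All other pairs on which $d\mathcal A[f]$ can be nonzero have total degree at least $k+2$, as required.

The contributions of the couplings that are not free have the same vanishing property. Since
\[
[\tilde X,\tilde X']=\widetilde{[X,X']}+d\mathcal A(X,X'),
\]
the space $E_j$ lies in the span of the $\tilde X$ with $\deg X\le j$ and the central fields of weight at most $j$. The fixed gauges are not modified, and they generate these central fields. So equality holds, by induction on $j$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $S_r$ be the admissible structures given by Theorem \ref{thm:model}, with their numbers $\lambda$ and $T$. Pass to a sequence along which $S_r$ converges to an admissible structure $S_\infty$. Let $x_1,\dots,x_p$ be the coordinates used in Lemma \ref{lem:flex}. Fix $\psi\in C_c^\infty(\Omega)$ equal to $1$ near the origin. Put
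\[
g(E)=-\int_E^\infty F_T(E')\,\frac{dE'}{E'},\qquad\text{so that}\qquad Eg'(E)=F_T(E).
\]
We modify $S_\infty$ in infinitely many steps, all small in $C^\infty$, so that (L2) holds with one constant.

The Fourier transform of $\mu\mapsto g(\mu^2)$ is negligible outside $[-rT,rT]$. By (L1) and (L2), the number $\lambda^{-Q}g(\Delta/\lambda^2)(x,x)$ is therefore determined, up to a negligible error, by the structure within distance $rT/\lambda$ of $x$. The same holds for $F_T$ in place of $g$. For large $w$ we have $rT/\lambda\le r^{-9a}$.

At step $j$ choose an interval $I_j\subset(0,1/\lambda^{(j-1)})$ lying to the left of the previous ones. Here $\lambda^{(j-1)}$ is the frequency chosen at the previous step. Choose $f_j\in C_c^\infty(I_j)$ with values in $[0,1]$ and equal to $1$ on a subinterval. Let $B_j$ be a small ball on which $\psi=1$ and all $f_j(x_k)=1$. Choose $\phi_j\in C_c^\infty(B_j)$ with $\phi_j\ge0$ and $\phi_j\neq0$.

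Now take $r$ large in our sequence. Add to each free coupling $f_j(x_k)$ times the difference between its values in $S_r$ and $S_\infty$, where $x_k$ is the coordinate belonging to it. Do the same with the metric on the first layer, using $f_j(x_1)$. On $B_j$ the form $\mathcal A$ then differs from that of $S_r$ by an exact form. So the structure there is isomorphic to $S_r$, by a volume preserving change of the central coordinates. Finally multiply the cometric by $1+\epsilon\phi_j$, call the Dirichlet Laplacian $\Delta_\epsilon$, and put
\[
\Theta(\epsilon)=\lambda^{-Q}\tr g(\Delta_\epsilon/\lambda^2).
\]

An eigenfunction of $\Delta_0$ satisfies $|\nabla^E\varphi_k|^2=\lambda_k^2\varphi_k^2-\frac12\Delta_0(\varphi_k^2)$. First order perturbation theory therefore gives
\[
\Theta'(0)=\lambda^{-Q}\int\phi_j(x)\,F_T(\Delta_0/\lambda^2)(x,x)\,dx+O(\lambda^{-2}).
\]
By locality and Theorem \ref{thm:model}, $|\Theta'(0)|\ge c_jr^{-a}$.

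Next, $|\Theta''|\le C_jT^4$. To see this, put $\mathcal K_\epsilon=(1+\Delta_\epsilon/\lambda^2)^{-1}$. Then $\mathcal K_\epsilon=\mathcal K_0^{1/2}(1+\epsilon B)^{-1}\mathcal K_0^{1/2}$ with $B$ bounded. By (L2), $\tr\mathcal K_0^l\le C\lambda^Q$ for $l>Q/2$. We have $g(\Delta_\epsilon/\lambda^2)=\mathcal K_\epsilon^l\,\tilde g(\mathcal K_\epsilon)$ with $\tilde g^{(k)}=O(T^k)$. The Fourier formula for $\tilde g(\mathcal K_\epsilon)$ and H\"older's inequality for Schatten norms give the bound.

So the values of $\Theta$ at $\epsilon=0,\ r^{-6a},\ 2r^{-6a}$ differ pairwise by at least $c_jr^{-7a}$. By locality, the function $\lambda^{-Q}\tr\psi\,g(\Delta_\epsilon/\lambda^2)$ has the same differences up to negligible errors. Each of the two functions can be smaller than $2r^{-8a}$ in modulus at only one of the three values. We fix a value of $\epsilon$ at which neither is. We take $r$ so large that the whole modification is at most $2^{-j}$ in $C^j$ on the ball of radius $j+2$, and as small as the uniformity in (L2) requires. Set $\lambda^{(j)}=\lambda$.

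The modifications converge to a smooth structure. It is equiregular of step $w+1$ by Lemma \ref{lem:flex}. The steps after the $j$-th are supported in $\bigcup_k\{0<x_k<1/\lambda^{(j)}\}$. By locality and (L2), they change the two normalized traces of step $j$ by $O(r^{-9a})$. So for the final structure, along our sequence,
\begin{equation}\label{eq:final}
|\tr g(\Delta/\lambda^2)|\ge r^{-8a}\lambda^Q,\qquad|\tr\psi\,g(\Delta/\lambda^2)|\ge r^{-8a}\lambda^Q .
\end{equation}

Suppose that $N(\lambda)=c\lambda^Q+O(\lambda^{Q-\delta})$. Then
\[
\tr g(\Delta/\lambda^2)=-\int N(\lambda\sqrt E)\,F_T(E)\,\frac{dE}{E}=O(T^{-\infty})\lambda^Q+O(\lambda^{Q-\delta}).
\]
For large $w$ we have $r\le\lambda^{3/w}$. Since $T\ge r$, \eqref{eq:final} forces $\delta\le24a/w$. The same argument applies to $N_\psi$. This proves the theorem with $a_0=50a$ and $s=w+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wave}]
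Suppose that the wave trace is conormal at zero. Let $\varrho$ be an even Schwartz function whose Fourier transform has small support and equals $1$ near $0$. Extend $dN_\psi$ to an even measure. Then $\varrho*dN_\psi$ is a symbol of some finite order.

Since $rT/\lambda\to0$, the trace $\tr\psi\,g(\Delta/\lambda^2)$ equals
\[
\frac12\int g(\mu^2/\lambda^2)\,(\varrho*dN_\psi)(\mu)\,d\mu
\]
up to a negligible error. Up to another such error, $g(E)$ is $e^{iTE}$ times a function with bounded derivatives, supported in a fixed compact subset of $(0,\infty)$. Integration by parts bounds the integral by $O(T^{-\infty})\lambda^C$. This is negligible, because $T\ge r$ and $\lambda\le r^w$. That contradicts \eqref{eq:final}.
\end{proof}

\end{document}
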